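\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm{(\arabic*)}, ref=(\arabic*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\MN}{\mathcal{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\code}[1]{\langle #1\rangle}

\title[Infinite periodic semigroups of reversible automata]{On the existence of infinite periodic semigroups generated by reversible automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a reversible Mealy automaton that generates an infinite periodic semigroup of polynomial growth. The construction also shows that the existence of a free subsemigroup of rank two is undecidable for reversible automata, and that the finiteness problem for automaton groups is undecidable.
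\end{abstract}

\maketitle

\section{Introduction}

A Mealy automaton is reversible if every letter permutes its states. This condition strongly restricts what the automaton can generate. Klimann \cite{Kli17} showed that the group of a bireversible automaton has exponential growth if it has an element of infinite order. Francoeur and Mitrofanov \cite{FM} then proved that the semigroup of any reversible automaton either is periodic or contains a free subsemigroup of rank two.

They left open whether ``periodic'' can be replaced by ``finite'' in this dichotomy or, equivalently, whether every infinite automaton group has an infinite orbit of periodic sequences. The replacement is known to be possible for automata with two states \cite{Kli16}, for connected invertible automata with three states \cite{KPS}, and for invertible automata that are not bireversible \cite{GKP,DR}. It is also known that an infinite automaton group has some infinite orbit \cite{DFRW1}. We show that the replacement is impossible in general, and that even exponential growth can fail.

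\begin{thm}\label{thm:example}
There is a reversible Mealy automaton whose semigroup is infinite, periodic and of polynomial growth. Its dual generates an infinite group under which every eventually periodic sequence has a finite orbit.
\end{thm}

Semigroups of reversible automata therefore fall into three non-empty classes. Our second theorem shows that no algorithm distinguishes any two of them.

\begin{thm}\label{thm:trichotomy}
Given a two-counter machine, started with empty counters, whose halting states are divided into accepting and rejecting ones, one can effectively construct a reversible Mealy automaton $\MN$ whose semigroup $P_{\MN}$ has the following properties:
\begin{enumerate}
\item if the machine rejects, then $P_{\MN}$ is finite;
\item if the machine runs forever, then $P_{\MN}$ is infinite and periodic;
\item if the machine accepts, then $P_{\MN}$ contains a free subsemigroup of rank two.
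\end{enumerate}
\end{thm}

By duality, this settles the finiteness problem for automaton groups, posed by Grigorchuk, Nekrashevych and Sushchansky \cite{GNS}.

\begin{cor}\label{cor:undecidable}
It is undecidable whether an invertible Mealy automaton generates a finite group. For the semigroup of a reversible Mealy automaton, finiteness, periodicity and the existence of a free subsemigroup of rank two are all undecidable.
\end{cor}

The closest earlier results are the following. Gillibert \cite{Gil14} proved that finiteness is undecidable for general automaton semigroups. Gillibert \cite{Gil18} and Bartholdi and Mitrofanov \cite{BM} proved that it is undecidable for cyclic subgroups of automaton groups. D'Angeli, Francoeur, Rodaro and W\"achter \cite{DFRW2} proved the same for principal left ideals in semigroups of reversible automata. The last two results control a computation through a prescribed element or prefix. Here we must control all elements on all sequences.

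We do so by self-simulation, an idea that we take from the work of G\'acs \cite{Gacs} on cellular automata and of Durand, Romashchenko and Shen \cite{DRS} on tilings. Our automaton reads a sequence of instructions and tests it locally. Blocks of instructions simulate single instructions of a second sequence, which undergoes the same test, and so on. A failure at any level makes the orbit finite, and no periodic sequence can be decoded indefinitely.

\subsection*{Organisation of the paper}
Section \ref{sec:prelim} fixes the notation and introduces gates, which are wreath recursions on free products of finite groups. In Section \ref{sec:gates}, we build a finite family of gates that simulates itself. In Section \ref{sec:rows}, we define the local test and study the sequences that pass it at every level. The results above are proved in Section \ref{sec:proofs}. Section \ref{sec:outlook} discusses the bireversible case, which remains open.

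\section{Preliminaries}\label{sec:prelim}

\subsection{Mealy automata}
We use the notation of \cite{FM}. A \emph{Mealy automaton} $\MM=(Q,A,\tau)$ consists of finite sets $Q$, $A$ and a map $\tau\colon Q\times A\to A\times Q$, written $\tau(q,a)=(q\cdot a,q@a)$. It is \emph{invertible} if every map $a\mapsto q\cdot a$ is bijective, and \emph{reversible} if every map $q\mapsto q@a$ is bijective. The two operations extend to words by the rules
\begin{align}
g\cdot uu'&=(g\cdot u)\,((g@u)\cdot u'), & g@uu'&=(g@u)@u',\label{eq:words}\\
(gh)\cdot u&=g\cdot(h\cdot u), & (gh)@u&=(g@(h\cdot u))\,(h@u).\label{eq:cocycle}
\end{align}
We call $g@u$ the \emph{section} of $g$ at $u$.

Let $P_{\MM}$ be the semigroup of transformations of $A^*$, or of $A^\omega$, induced by $Q^*$. Let $D_{\MM}$ be the semigroup of transformations of $Q^*$ induced by $A^*$. Exchanging $Q$ and $A$ gives the \emph{dual} automaton $\partial\MM$. It is reversible exactly when $\MM$ is invertible, and $P_{\partial\MM}$ is anti-isomorphic to $D_{\MM}$. It therefore suffices to study $D_{\MM}$ for invertible $\MM$.

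An element has \emph{finite order} if it has finitely many distinct powers, and a semigroup is \emph{periodic} if all its elements have finite order. The following statements are proved in \cite{FM}; the first is classical.

\begin{thm}\label{thm:FM}
Let $\MM$ be an invertible automaton such that $P_{\MM}$ is a group.
\begin{enumerate}
\item $P_{\MM}$ is finite if and only if $D_{\MM}$ is finite.
\item A non-empty word $u\in A^*$ has finite order in $D_{\MM}$ if and only if the orbit $P_{\MM}\cdot u^\omega$ is finite.
\item If $D_{\MM}$ is not periodic, it contains a free subsemigroup of rank two.
\end{enumerate}
\end{thm}

\subsection{Gates}
Let $F$ be a free product of finitely many finite groups and let $Q\subseteq F$ be the union of the factors. We write $Q^n\subseteq F$ for the finite set of products of $n$ elements of $Q$. Note that $1\in Q$.

\begin{defn}
A \emph{gate} on $F$ consists of a finite non-empty set $S$ of \emph{settings}, a left action $\cdot$ of $F$ on $S$, and a map $@\colon F\times S\to F$, such that \eqref{eq:cocycle} holds and $Q@S\subseteq Q$.
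\end{defn}

Condition \eqref{eq:cocycle} describes a homomorphism from $F$ to the wreath product $F\wr_S\operatorname{Sym}(S)$. A gate can therefore be defined independently on each free factor.

A \emph{setting} of a word of gates $\gamma_1\dots\gamma_n$ is a word $u=s_1\dots s_n$, where $s_i$ is a setting of $\gamma_i$. We regard the gates as part of the data of $u$. The rules \eqref{eq:words} define $g\cdot u$ and $g@u$ for $g\in F$, and \eqref{eq:cocycle} remains valid. In particular, $Q^k@u\subseteq Q^k$ for all $k$. The map $\varphi_u\colon F\to F$, $g\mapsto g@u$, is a homomorphism on the stabiliser of $u$, and in general it satisfies
\begin{equation}\label{eq:recover}
g@(h\cdot u)=\varphi_u(gh)\,\varphi_u(h)^{-1}.
\end{equation}
We call $u$ \emph{fatal} if the set $F@u$ is finite. Since $\varphi_{uu'}=\varphi_{u'}\circ\varphi_u$, a setting with a fatal subword is fatal.

\subsection{Arithmetic machines}\label{sec:machines}
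We use the arithmetic form of counter machines, due to Minsky \cite{Min} and Conway \cite{Con}.

\begin{defn}
An \emph{arithmetic machine} consists of an integer $N\geq1$, a partition of $\ZZ/N\ZZ$ into \emph{working}, \emph{accepting} and \emph{rejecting} residues, and a positive rational $\rho_r$ for each non-rejecting residue $r$. We require that $\rho_rn$ be an integer whenever $n\equiv r$, that $\rho_r=1$ for accepting $r$, and that $1$ be working.
\end{defn}

Note that $N\rho_r$ is an integer. Put $n_0=1$, and put $n_{k+1}=\rho_{n_k}n_k$ as long as $n_k$ is not rejecting. The machine \emph{accepts} if some $n_k$ is accepting, \emph{rejects} if some $n_k$ is rejecting, and \emph{runs forever} otherwise.

A two-counter machine can be effectively converted into an arithmetic machine with the same outcome. We may assume that its initial state is not halting. Assign the number $1$ to this state and distinct primes larger than $3$ to the others, and let $N$ be six times the product of these primes. Encode the configuration with state number $p$ and counters $a,b$ by $2^a3^bp$. Its residue determines the state and which counters vanish, hence the factor by which the next instruction multiplies it. Residues divisible by two of the state primes are declared rejecting.

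\section{Gates that simulate themselves}\label{sec:gates}

In this section, we fix a finite non-empty set $B$, a binary relation $\to$ on $B$, an integer $m\geq1$ and an injective map $b\mapsto\code b$ from $B$ to $\{0,1\}^m$.

\subsection{The group}
Let $V=B\times\{0,1\}^{<m}$, and identify $b\in B$ with the pair formed by $b$ and the empty word. For $\epsilon\in\{0,1\}$, define a partial map $\delta_\epsilon$ on $V$ by
\[
\delta_\epsilon(b,w)=\begin{cases}(b,w\epsilon)&\text{if }|w|<m-1,\\ b'&\text{if }w\epsilon=\code{b'}\text{ and }b\to b'.\end{cases}
\]
For $w=\epsilon_1\dots\epsilon_n$, put $\delta_w=\delta_{\epsilon_n}\circ\dots\circ\delta_{\epsilon_1}$. Thus, for $b\in B$ and $|w|=m$, we have $\delta_w(b)=b'$ if $w=\code{b'}$ and $b\to b'$, and $\delta_w(b)$ is undefined otherwise.

Let $I=\{0,1,2,3\}$. Let $K$ be the vector space over $\mathbb F_3$ whose basis consists of a vector $z$ and of vectors $e_{i,v}$, for $i\in I$ and $v\in V$. Put
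\[F=K_0*K_1*K_2*K_3,\]
where each $K_i$ is a copy of the additive group of $K$. We write $[k]_i$ for the copy of $k$ in $K_i$ and
\[[k]_i^{a}=[-a]_0\,[k]_i\,[a]_0\qquad(a,k\in K).\]
By convention, $e_{i,v}=0$ and $[k]_i=1$ whenever an index is undefined.

For $b\in B$, define an endomorphism $E_b$ of $F$ by
\[E_b([k]_i)=[k]_1^{e_{i,b}}.\]
It is injective by the normal form theorem for free products. The conjugating vector records both the factor $i$ and the element $b$.

\subsection{The gates}
We use three kinds of gates on $F$.

\subsubsection*{Sorting gates}
Let $c\colon I\to\{1,2,3\}$ be a map. For $s\in K$, define a partial map $\pi^c_s$ on $I$ as follows. We put $\pi_s^c(0)=0$. For $j\neq0$, we put $\pi_s^c(j)=c(i)$ if $s=e_{i,b}$ for some $i\in I$ and $b\in B$, and we leave $\pi^c_s(j)$ undefined otherwise.

The gate $M_c$ has set of settings $K$. We let $[k]_0\cdot s=s+k$, the other factors act trivially, and
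\[[k]_j@s=[k]_{\pi^c_s(j)}\qquad(j\in I).\]
We write $M$ for $M_c$ when $c$ is the constant map $1$.

\subsubsection*{Linear gates}
Define families $\mu^c=(\mu^c_s)_{s\in K}$ and $\nu^\epsilon=(\nu^\epsilon_s)_{s\in K}$ of linear maps of $K$, all fixing $z$, by
\[\mu^c_s(e_{j,v})=e_{\pi^c_s(j),v},\qquad \nu^\epsilon_s(e_{j,v})=e_{j,\delta_\epsilon(v)}.\]
Let $\lambda$ be one of these families and let $i\neq j$ be in $I$. The gate $L(i,j,\lambda)$ has set of settings $K$. We let $[k]_i\cdot s=s+k$, and the other factors act trivially. We put $[k]_j@s=[\lambda_s(k)]_j$, and $q@s=q$ on the factors other than $K_j$.

We write $W_\epsilon=L(2,0,\nu^\epsilon)$, and $W_w=W_{\epsilon_1}\dots W_{\epsilon_m}$ for $w=\epsilon_1\dots\epsilon_m$.

\subsubsection*{The gate $O$}
This gate will only serve to produce elements of infinite order. Its settings are $1,2,3,4$. For $k\in K$, let $\bar k\in\mathbb F_3z$ be its component along $z$ and let $\psi(k)\in\mathbb F_3$ be the sum of its other coordinates. The element $[k]_1$ acts as $(1\,2\,3)^{\psi(k)}$, the element $[k]_2$ acts as $(2\,3\,4)^{\psi(k)}$, and $K_0,K_3$ act trivially. We put
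\[[k]_1@s=[\bar k]_1\quad(s\neq4),\qquad [k]_2@s=[\bar k]_2\quad(s\neq1),\]
and $q@s=q$ for $q\in Q$ in all other cases.

\medskip
Each of these definitions satisfies \eqref{eq:cocycle} on each factor. Every gate has $K_0@s\subseteq K_0$. Hence, for every setting $u$ of a word of gates, every $Y\subseteq F$ and every $\beta\in K_0$,
\begin{equation}\label{eq:sandwich}
(K_0Y\beta)@u\subseteq K_0\,\bigl(Y@(\beta\cdot u)\bigr)\,(\beta@u),\qquad \beta@u\in K_0.
\end{equation}

\begin{lemma}\label{lem:O}
For every $n$, the group $F$ is transitive on the settings of $O^n$.
\end{lemma}
\begin{proof}
This is clear for $n=1$. By induction, it suffices to show that $\varphi_2$ maps the stabiliser of the setting $2$ onto $F$. The image contains $K_0$ and $K_3$. Let $e\neq z$ be a basis vector. The element $h=[2e]_2$ sends $2$ to $4$ with trivial section, so $h^{-1}[k]_1h$ fixes $2$ with section $[k]_1$. We obtain $K_2$ in the same way from $[2e]_1$, which sends $2$ to $1$.
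\end{proof}

Let $\Omega$ consist of $0$ and the vectors $e_{i,v}$. Let $\Lambda\leq F$ be generated by the elements $[k]_j^a$ with $j\neq0$ and $a\in\Omega$, and let $H\leq\Lambda$ be generated by the subgroups $E_b(F)$, $b\in B$. The next lemma says that a sorting gate brings an arbitrary input essentially into $H$, and that on $\Lambda$ all its settings but one have finite image.

\begin{lemma}\label{lem:sort}
Let $s$ be a setting of $M_c$.
\begin{enumerate}
\item The group $\Lambda$ fixes $s$. For $j\neq0$, we have $[k]_j^a@s=[k]^a_{c(i)}$ if $s+a=e_{i,b}$ for some $i\in I$ and $b\in B$, and $[k]_j^a@s=1$ otherwise.
\item If $s\neq0$, then $\Lambda@s\subseteq Q^3$.
\item If $M_c=M$, then $F@s\subseteq K_0H[-s]_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:cocycle}.

A non-zero vector can be written in at most one way as $a'-a$ with $a,a'\in\Omega$. Indeed, $1\neq-1$ in $\mathbb F_3$, so the coordinates equal to $1$ determine $a'$ and those equal to $-1$ determine $a$. Hence, for $s\neq0$, the homomorphism $\varphi_s|_\Lambda$ kills the generators $[k]_j^a$ for all but at most one value of $a$. By (1), its image lies in a single subgroup $[-a]_0K_{c(i)}[a]_0$. This proves (2).

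For (3), put $\theta(g,s)=[-(g\cdot s)]_0\,(g@s)\,[s]_0$. Then $\theta(gh,s)=\theta(g,h\cdot s)\theta(h,s)$. For $q\in Q$, the element $\theta(q,s)$ is either trivial or of the form $[k]_1^{e_{i,b}}$. Therefore $\theta$ takes its values in $H$.
\end{proof}

\subsection{Simulating one gate}
To each gate $\gamma$ we attach a map $c_\gamma\colon I\to\{1,2,3\}$ and a gate $\gamma^\sharp$ with the same set of settings as $\gamma$:
\[
\begin{array}{c|l|c}
\gamma&\multicolumn{1}{c|}{c_\gamma}&\gamma^\sharp\\ \hline
M_c&0\mapsto1,\ \text{the others}\mapsto2&L(1,0,\mu^c)\\
L(i,j,\lambda)&i\mapsto1,\ j\mapsto2,\ \text{the others}\mapsto3&L(1,2,\lambda)\\
O&1\mapsto1,\ 2\mapsto2,\ \text{the others}\mapsto3&O
\end{array}
\]

\begin{lemma}\label{lem:simulate}
Let $b\in B$ and let $u=(s',s,s'')$ be a setting of $M_{c_\gamma}\gamma^\sharp M$. If $s'=s''=0$, then for all $g\in F$,
\[E_b(g)\cdot u=(0,g\cdot s,0),\qquad E_b(g)@u=E_b(g@s),\]
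where $g\cdot s$ and $g@s$ are computed in $\gamma$. Otherwise, $E_b(F)@u\subseteq Q^3$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sort}(2), we may assume that $s'=0$. Then $E_b(g)$ fixes $s'$ with section $E'(g)$, where $E'$ is the endomorphism $[k]_i\mapsto[k]_{c_\gamma(i)}^{e_{i,b}}$. Let $\Phi\colon\Lambda\to F$ be the homomorphism given by the setting $0$ of $M$, and write $\cdot^\sharp$ and $@^\sharp$ for the operations of $\gamma^\sharp$. We claim that, for all $g$ and $s$,
\[E'(g)\cdot^\sharp s=g\cdot s,\qquad E'(g)@^\sharp s\in\Lambda,\qquad \Phi(E'(g)@^\sharp s)=E_b(g@s).\]
The result then follows from Lemma \ref{lem:sort} applied to $s''$. By \eqref{eq:cocycle}, it suffices to prove the claim for $g=[k]_n$, with $n\in I$.

Suppose first that $\gamma=M_c$. If $n=0$, then $E'(g)=[k]_1^{e_{0,b}}$ adds $k$ to $s$. It is its own section, because all maps of the family $\mu^c$ fix $e_{0,b}$, and $\Phi$ sends it to $E_b(g)=E_b(g@s)$. If $n\neq0$, then $E'(g)=[k]_2^{e_{n,b}}$ fixes $s$ with section $[k]_2^a$, where $a=e_{\pi^c_s(n),b}$. The image of this section under $\Phi$ is $E_b([k]_{\pi^c_s(n)})=E_b(g@s)$. This includes the case where $\pi^c_s(n)$ is undefined, since then $a=0$ and both sides are trivial.

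For the other gates, we have $g@s=[k']_n$ for some $k'$. In $\gamma^\sharp$, the elements of $K_0$ act trivially and are their own sections, while $[k]_{c_\gamma(n)}$ sends $s$ to $g\cdot s$ with section $[k']_{c_\gamma(n)}$. Thus $E'(g)$ sends $s$ to $g\cdot s$ with section $E'(g@s)$. We conclude by noting that $\Phi\circ E'=E_b$.
\end{proof}

\subsection{Blocks}
For a gate $\gamma$ and $w\in\{0,1\}^m$, define the \emph{block}
\[\sigma(\gamma,w)=M_{c_\gamma}\,\gamma^\sharp\,M\,W_w\,M.\]
It has length $\ell=m+4$. A setting of a block is \emph{clean} if the three sorting gates are set to $0$. Its \emph{content} is the setting of $\gamma^\sharp$, regarded as a setting of $\gamma$. These terms extend block by block to concatenations of blocks.

For a setting $s$ of any of our gates, define a partial map $\pi_s$ on $I$ by $[z]_i@s=[z]_{\pi_s(i)}$. It equals $\pi_s^c$ for $M_c$, and it is the identity for the other gates.

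\begin{prop}\label{prop:block}
Let $u$ be a setting of $\sigma(\gamma,w)$ with content $s$, and let $b\in B$.
\begin{enumerate}
\item Suppose that $u$ is clean and that $w=\code{b'}$ with $b\to b'$. Then, for all $g\in F$, the setting $E_b(g)\cdot u$ is clean with content $g\cdot s$, and $E_b(g)@u=E_{b'}(g@s)$.
\item If the hypotheses of {\rm(1)} fail, then $E_b(F)@u\subseteq Q^3$.
\item Either $F@u\subseteq Q^5$, or there are $b'\in B$ and $\beta\in K_0$ with $w=\code{b'}$ and $F@u\subseteq K_0E_{b'}(F)\beta$.
\item The restriction of $\varphi_u$ to $K_0$ is the linear map that fixes $z$ and sends $e_{i,v}$ to $e_{\pi_s(i),\delta_w(v)}$.
\end{enumerate}
\end{prop}
\begin{proof}
The subgroup $K_0*K_1$ fixes every setting of $W_w$. Each such setting therefore induces a homomorphism on it, which sends $[k]_1^{e_{i,b}}$ to $[k]_1^{e_{i,\delta_w(b)}}$. It sends $E_b(g)$ to $E_{b'}(g)$ if $\delta_w(b)=b'$, and it sends $E_b(F)$ into $K_1$ if $\delta_w(b)$ is undefined. Parts (1) and (2) now follow from Lemma \ref{lem:simulate}, and from Lemma \ref{lem:sort} applied to the last gate.

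For (3), write $u=u_1u_2$, where $u_2$ is the setting of $W_wM$. By Lemma \ref{lem:sort}(3), we have $F@u_1\subseteq K_0H\beta_1$ for some $\beta_1\in K_0$. Consider the image of $H$ under the setting $\beta_1\cdot u_2$. If $w$ is not of the form $\code{b'}$, then $W_w$ sends $H$ into $K_1$, and the final image lies in $Q$. If $w=\code{b'}$, then $W_w$ sends $H$ into the subgroup of $\Lambda$ generated by $E_{b'}(F)$ and $K_1$. By Lemma \ref{lem:sort}, the last gate sends this subgroup into $E_{b'}(F)$ if it is set to $0$, and into $Q^3$ otherwise. We conclude by \eqref{eq:sandwich}.

For (4), the sorting gates leave the elements of $K_0$ unchanged. The gate $\gamma^\sharp$ applies to them the linear map $e_{i,v}\mapsto e_{\pi_s(i),v}$, and $W_w$ applies the linear map $e_{i,v}\mapsto e_{i,\delta_w(v)}$. Both maps fix $z$.
\end{proof}

\section{Rows of gates}\label{sec:rows}

Let $\Sigma$ be the finite set of formal symbols $M_c$, $L(i,j,\mu^c)$, $L(i,j,\nu^\epsilon)$ and $O$. Neither $\Sigma$ nor the table defining $c_\gamma$ and $\gamma^\sharp$ depends on $B$, $\to$, $m$ or the code. We may therefore use these symbols to define $B$ without circularity, and only afterwards interpret them as gates.

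\subsection{The local rules}
Fix an arithmetic machine. Let $\ell$ be a large multiple of $N$, and put $m=\ell-4$ and $m'=\lfloor m/3\rfloor$. A \emph{label} is a tuple $x=(\gamma,r,d,t,\epsilon)$, where
\[\gamma\in\Sigma,\qquad r,d\in\ZZ/N\ZZ,\qquad t\in\ZZ/\ell\rho_r\ZZ,\qquad\epsilon\in\{0,1\},\]
and $r$ is not rejecting. We write $\gamma(x)$, $r(x)$, and so on for its entries, and we call $x$ \emph{marked} if $\epsilon=1$. The number of labels is at most linear in $\ell$. We can thus choose $\ell$ so that this number and $\ell$ itself are at most $2^{m'}$. Fix an injective code $x\mapsto\code x\in\{0,1\}^{m'}$.

A \emph{tile} is a triple $(x,y,p)$, formed by an \emph{own label} $x$, a \emph{parent label} $y$ and an integer $0\leq p<\ell$, subject to two conditions. Positions in a block are numbered from $0$.
\begin{enumerate}[label=\rm{(T\arabic*)}]
\item If $r(x)$ is accepting, then $\gamma(x)=O$. If $r(x)$ is working, then $\gamma(x)$ is the symbol at position $p$ of $\sigma(\gamma(y),w)$, for some $w\in\{0,1\}^m$ beginning with $\code y$.
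\item The label $x$ is marked with $t(x)=0$ if and only if $y$ is marked and $p=0$.
\end{enumerate}
Let $B$ be the set of tiles. We put $(x,y,p)\to(x',y',p')$ if the following conditions hold.
\begin{enumerate}[label=\rm{(R\arabic*)}]
\item We have $r(x')=r(x)$ and $p'\equiv p+1\pmod\ell$. If $p'\neq0$, then $y'=y$.
\item If $x'$ is not marked, then $d(x')=d(x)+1$ and $t(x')=t(x)$.
\item If $x'$ is marked, then $d(x)+1=r(x)$, $d(x')=0$ and $t(x')=t(x)+1$.
\end{enumerate}
The code $\code b$ of $b=(x,y,p)$ is $\code x\code y$ followed by $p$ written with $m-2m'$ binary digits. The set $B$ is non-empty by the case $k=0$ of Lemma \ref{lem:exist} below. From now on, $F$ and the gates are those of Section \ref{sec:gates} for these data.

For $b=(x,y,p)$, we put $\gamma(b)=\gamma(x)$ and $\sigma(b)=\sigma(\gamma(b),\code b)$. We extend $\gamma$ and $\sigma$ to sequences by concatenation. A tile is \emph{marked} if its own label is.

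A \emph{row} is a finite or right-infinite sequence of tiles in which consecutive tiles are related by $\to$. Its \emph{residue} is the common value of $r(x)$. A \emph{segment} consists of $\ell$ consecutive tiles of a row with $p=0,\dots,\ell-1$. These tiles share their parent label $y$. Each digit of $w$ affects only one position of a block, so (T1) gives the following.

\begin{lemma}\label{lem:segment}
In a row with working residue, the gates of a segment with parent label $y$ form a block $\sigma(\gamma(y),w)$, where $w$ begins with $\code y$. If $w=\code b$ for a tile $b$, then $y$ is the own label of $b$ and this block is $\sigma(b)$.\qed
\end{lemma}

\subsection{Decoding a row}
An infinite row $\xi$ is \emph{live} if $\gamma(\xi)$ has an infinite setting with no fatal prefix. Every tail of a live row is live. We say that $\xi$ has \emph{spacing} $n$ if, from some point on, its marked tiles occupy exactly one class of positions modulo $n$. By (R2) and (R3), the residue of such a row is $n$ modulo $N$. In particular, $n$ is not rejecting.

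\begin{lemma}\label{lem:decode}
Let $\xi$ be a live row of spacing $n$, where $n$ is working. Then there is a live row $\eta$ of spacing $\rho_nn$. If $\xi$ is eventually periodic with period $T$, then $\ell$ divides $T$ and $\eta$ is eventually periodic with period $T/\ell$.
\end{lemma}
\begin{proof}
Passing to a tail, we may assume that $\xi$ is a concatenation of segments. Let $u_0u_1u_2\dots$ be a setting with no fatal prefix, where $u_i$ is the setting of the $i$th segment. By Lemma \ref{lem:segment} and Proposition \ref{prop:block}(3), we have $F@u_0\subseteq K_0E_{b_0}(F)\beta$ for some $b_0\in B$ and $\beta\in K_0$.

Write $\beta\cdot u_1u_2\dots=U_1U_2\dots$, with $|U_i|=\ell$. By \eqref{eq:sandwich}, the set $E_{b_0}(F)@U_1\dots U_k$ is infinite for every $k$. Apply parts (1) and (2) of Proposition \ref{prop:block} successively to $U_1,U_2,\dots$. Case (2) never occurs. Using Lemma \ref{lem:segment}, we obtain a row $b_0b_1b_2\dots$ such that each $U_i$ is a clean setting of $\sigma(b_i)$ and
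\[E_{b_0}(g)@U_1\dots U_k=E_{b_k}(g@s_1\dots s_k)\qquad(g\in F),\]
where $s_i$ is the content of $U_i$. It follows that no $s_1\dots s_k$ is fatal, so $\eta=b_1b_2\dots$ is live.

By (R2) and (R3), the marked tiles of $\xi$ with $t=0$ eventually occupy exactly one class of positions modulo $\ell\rho_nn$. By (T2), they are the first tiles of the segments whose parent label is marked. These parent labels are the own labels of the $b_i$, so $\eta$ has spacing $\rho_nn$.

Finally, a period $T$ of a tail of $\xi$ is a multiple of $\ell$ by (R1). The word $\sigma(b)$ determines $b$, so $T/\ell$ is a period of a tail of $\eta$.
\end{proof}

\begin{cor}\label{cor:live}
If there is a live row of spacing $1$, the machine does not reject. If there is an eventually periodic one, the machine accepts.
\end{cor}
\begin{proof}
Suppose that $n_0,\dots,n_{k-1}$ are working. Applying Lemma \ref{lem:decode} $k$ times gives a row of spacing $n_k$, so $n_k$ is not rejecting. If the initial row is eventually periodic with period $T$, we also find that $\ell^k$ divides $T$. This cannot hold for all $k$.
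\end{proof}

\subsection{Constructing rows}
The next lemma involves only the symbols of $\Sigma$.

\begin{lemma}\label{lem:exist}
Suppose that $n_0,\dots,n_{k-1}$ are working and that $n_k$ is not rejecting. Then there are periodic infinite rows $\xi_0,\dots,\xi_k$, each beginning with a segment, such that all tiles of $\xi_0$ are marked, $\xi_k$ has residue $n_k$, and $\gamma(\xi_j)=\sigma(\xi_{j+1})$ for $j<k$.
\end{lemma}
\begin{proof}
We define labels $x_j(i)$ for $0\leq j\leq k+1$ and $i\geq0$. Write $i=tn_j+d$ with $0\leq d<n_j$. The entries $r,d,t$ of $x_j(i)$ are the classes of $n_j,d,t$, and $x_j(i)$ is marked exactly when $n_j$ divides $i$. For $j\leq k$, the $i$th term of $\xi_j$ is
\[\bigl(x_j(i),\ x_{j+1}(\lfloor i/\ell\rfloor),\ i\bmod\ell\bigr).\]

We choose the gates by descending induction on $j$. All labels $x_{k+1}(i)$ receive the gate $M$. If $n_k$ is accepting, all labels $x_k(i)$ receive the gate $O$. If $n_k$ is working, each segment of $\xi_k$ receives the block $\sigma(M,\code y0\dots0)$, where $y$ is its parent label. For $j<k$, we put $\gamma(\xi_j)=\sigma(\xi_{j+1})$.

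These sequences are periodic, and they satisfy (T1) and (R1)--(R3) by construction. Both sides of (T2) say that $\ell n_{j+1}$ divides $i$.
\end{proof}

Let $u$ be a setting of the first $n$ gates of $\xi_{j+1}$. Its \emph{lift} $\tilde u$ is the clean setting of the first $\ell n$ gates of $\xi_j$ that has content $u$ and all other entries $0$. Since $\xi_{j+1}$ is periodic, its first tile has a predecessor $b$ for $\to$. By Proposition \ref{prop:block}(1), the setting $E_b(g)\cdot\tilde u$ has content $g\cdot u$, and $E_b(g)@\tilde u=E_{b'}(g@u)$ for a tile $b'$ independent of $g$. As $E_{b'}$ is injective, we get
\begin{equation}\label{eq:lift}
|F\cdot\tilde u|\geq|F\cdot u|,\qquad |F@\tilde u|\geq|F@u|.
\end{equation}

\section{Periodic semigroups}\label{sec:proofs}

\subsection{The automaton}
Let $B_0$ be the set of marked tiles. Let $\widehat F$ be the free product of copies $F_b$ of $F$, one for each $b\in B_0$, and write $g_b$ for the copy of $g$ in $F_b$. Let $\widehat Q\subseteq\widehat F$ be the union of the copies of $Q$. Let $A$ be the set of pairs $(b,s)$, where $b\in B_0$ and $s$ is a setting of $\gamma(b)$. We define a gate on $\widehat F$, with set of settings $A$, by
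\[
\bigl(g_b\cdot(b',s),\ g_b@(b',s)\bigr)=\begin{cases}\bigl((b',g\cdot s),\ (g@s)_{b'}\bigr)&\text{if }b\to b',\\ \bigl((b',s),\ 1\bigr)&\text{otherwise.}\end{cases}
\]
Its restriction to $\widehat Q\times A$ is an invertible Mealy automaton $\MM$, computable from the machine. The semigroup $P_{\MM}$ is a quotient of $\widehat F$, hence a group.

Two words $\mathbf u,\mathbf u'\in A^*$ are equal in $D_{\MM}$ if and only if $\varphi_{\mathbf u}=\varphi_{\mathbf u'}$ on $\widehat F$. One implication holds because $\widehat Q$ generates $\widehat F$ as a monoid. For the other, the letters of the word $(q_n\dots q_1)@\mathbf u\in\widehat Q^*$ are the elements $q_i@(q_{i-1}\dots q_1\cdot\mathbf u)$, which $\varphi_{\mathbf u}$ determines by \eqref{eq:recover}.

Note that $\widehat F@(b,s)\subseteq F_b$. Moreover, for $\mathbf u=(b_1,s_1)\dots(b_n,s_n)$, we have
\begin{equation}\label{eq:wrap}
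g_{b_0}@\mathbf u=\begin{cases}(g@s_1\dots s_n)_{b_n}&\text{if }b_0b_1\dots b_n\text{ is a row},\\1&\text{otherwise.}\end{cases}
\end{equation}
In the first case, $g_{b_0}\cdot\mathbf u$ is obtained from $\mathbf u$ by replacing $s_1\dots s_n$ with $g\cdot s_1\dots s_n$.

\begin{lemma}\label{lem:dead}
Let $\zeta=(b_0,s_0)(b_1,s_1)\dots\in A^\omega$. If $\zeta$ has a fatal prefix, then $P_{\MM}\cdot\zeta$ is finite. Otherwise, $b_1b_2\dots$ is a live row of spacing $1$.
\end{lemma}
\begin{proof}
If $\zeta=\mathbf u\zeta'$ with $\mathbf u$ fatal, then $g\cdot\zeta=(g\cdot\mathbf u)((g@\mathbf u)\cdot\zeta')$ takes finitely many values as $g$ ranges over $\widehat F$. The second claim follows from \eqref{eq:wrap} and the inclusion $\widehat F@(b_0,s_0)\subseteq F_{b_0}$.
\end{proof}

\begin{prop}\label{prop:three}
\leavevmode
\begin{enumerate}
\item If the machine rejects, then $P_{\MM}$ and $D_{\MM}$ are finite.
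\item If it runs forever, then $P_{\MM}$ and $D_{\MM}$ are infinite, every eventually periodic sequence has a finite $P_{\MM}$-orbit, and $D_{\MM}$ is periodic.
\item If it accepts, then $D_{\MM}$ contains a free subsemigroup of rank two.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Corollary \ref{cor:live} and Lemma \ref{lem:dead}, every sequence has a fatal prefix. By compactness, there is $n$ such that all words of $A^n$ are fatal. The action of $g\in\widehat F$ on $A^\omega$ is determined by its action on $A^n$ and its sections at the words of $A^n$, which leaves finitely many possibilities. Thus $P_{\MM}$ is finite, and so is $D_{\MM}$ by Theorem \ref{thm:FM}.

(2) By Corollary \ref{cor:live} and Lemma \ref{lem:dead}, every eventually periodic sequence has a fatal prefix, and hence a finite orbit. By Theorem \ref{thm:FM}, $D_{\MM}$ is periodic.

Apply Lemma \ref{lem:exist} with an arbitrary $k$. The first gate of $\xi_k$ is a sorting gate. Its setting $0$ is not fatal, since by Lemma \ref{lem:sort}(1) it induces an injective map on $E_b(F)$. Lifting this setting $k$ times and using \eqref{eq:lift}, we obtain a non-fatal setting of the first $\ell^k$ gates of $\xi_0$. The first tile of $\xi_0$ has a predecessor in $B_0$, so \eqref{eq:wrap} yields a non-fatal word of length $\ell^k$ in $A^*$.

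Suppose that $D_{\MM}$ is finite. By Ramsey's theorem, every sufficiently long word has a non-empty subword that is idempotent in $D_{\MM}$. Hence there is a non-empty non-fatal word $\mathbf u$ with $\varphi_{\mathbf u^n}=\varphi_{\mathbf u}$ for all $n\geq1$. Then $\mathbf u^\omega$ has no fatal prefix, a contradiction. So $D_{\MM}$ is infinite, and so is $P_{\MM}$.

(3) Apply Lemma \ref{lem:exist} with the least $k$ such that $n_k$ is accepting. Then $\gamma(\xi_k)=O^\omega$. Lifting a constant setting of $O^\omega$ $k$ times gives a periodic setting of $\gamma(\xi_0)$. Paired with $\xi_0$, it forms a periodic sequence $\mathbf u^\omega\in A^\omega$. By Lemma \ref{lem:O}, \eqref{eq:lift} and the sentence following \eqref{eq:wrap}, the prefix of length $\ell^kn$ of this sequence has an orbit of size at least $4^n$. Thus $P_{\MM}\cdot\mathbf u^\omega$ is infinite, and Theorem \ref{thm:FM} applies.
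\end{proof}

\subsection{Growth}

\begin{prop}\label{prop:growth}
If the machine has no accepting residue, then the growth of $D_{\MM}$ is bounded by a polynomial.
\end{prop}
\begin{proof}
Let $f(n)$ be the number of maps $\varphi_u\colon F\to F$, where $u$ is a setting of $\gamma(\xi)$ and $\xi$ is a row of length at most $n$. We allow the empty row, so $f(0)=1$.

By \eqref{eq:wrap}, the element of $D_{\MM}$ represented by $(b_0,s_0)\dots(b_n,s_n)$ is determined by the first and last letters, by whether $b_0\dots b_n$ is a row and, if it is, by $\varphi_{s_1\dots s_n}$. It is therefore enough to find a constant $C$ with
\[f(n)\leq C f(\lfloor n/\ell\rfloor)\qquad(n\geq1),\]
since this gives $f(n)\leq C\,n^{\log_\ell C}$. We call data \emph{bounded} if they range over a finite set independent of $n$. We will show that each map $\varphi_u$ counted by $f(n)$ is determined by bounded data and at most one map counted by $f(\lfloor n/\ell\rfloor)$.

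We may assume that $|u|\geq2\ell$. Let $u_1$ be the prefix of $u$ that ends with the first segment of $\xi$. Then $|u_1|<2\ell$, so $u_1$ is bounded. If $F@u_1\subseteq Q^5$, then $\varphi_u$ is determined by $u_1$ and by the map $Q^5\to Q^5$ induced by the rest of $u$, and we are done.

Otherwise, Lemma \ref{lem:segment} and Proposition \ref{prop:block}(3) give $b_0\in B$, $\beta\in K_0$ and maps $\alpha\colon F\to K_0$ and $h\colon F\to F$ such that
\[g@u_1=\alpha(g)\,E_{b_0}(h(g))\,\beta\qquad(g\in F).\]
We choose them once for each $u_1$. Write $u=u_1u_2u_3$, where $u_2$ is as long as possible subject to the following condition: $U=\beta\cdot u_2$ is a clean setting of $\sigma(b_1\dots b_k)$ for some row $b_0b_1\dots b_k$, with $k\geq0$. Let $u'$ be the content of $U$. It is a setting of $\gamma(b_1\dots b_k)$, and $k\leq n/\ell$.

Put $\beta'=\beta@u_2$ and $U_g=E_{b_0}(h(g))\cdot U$. By \eqref{eq:cocycle} and Proposition \ref{prop:block}(1), the setting $U_g$ has content $h(g)\cdot u'$, and
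\begin{equation}\label{eq:growth}
g@u_1u_2=(\alpha(g)@U_g)\;E_{b_k}\bigl(\varphi_{u'}(h(g))\bigr)\;\beta'.
\end{equation}
By Proposition \ref{prop:block}(4), $U_g$ induces on $K_0$ the linear map that fixes $z$ and sends $e_{i,v}$ to $e_{\pi(i),\delta(v)}$. Here $\delta=\delta_{\code{b_1}\dots\code{b_k}}$ is a partial map on the finite set $V$, and by \eqref{eq:recover} the partial map $\pi$ is given by
\[[z]_{\pi(i)}=[z]_i@(h(g)\cdot u')=\varphi_{u'}\bigl([z]_ih(g)\bigr)\,\varphi_{u'}(h(g))^{-1}.\]
Thus $\varphi_{u_1u_2}$ is determined by $\varphi_{u'}$ and the bounded data $u_1$, $\delta$, $b_k$ and $\beta'$.

It remains to account for $u_3$. If $|u_3|<\ell$, it is bounded. Otherwise, write $u_3=u_4u_5$ with $|u_4|=\ell$. By Lemma \ref{lem:segment} and the maximality of $u_2$, the setting $\beta'\cdot u_4$ falls under Proposition \ref{prop:block}(2) for $b=b_k$. By \eqref{eq:growth} and \eqref{eq:sandwich}, we get $F@u_1u_2u_4\subseteq Q^5$. So $\varphi_u$ is determined by $\varphi_{u_1u_2}$, by $u_4$ and by the map $Q^5\to Q^5$ induced by $u_5$. The last two are bounded.
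\end{proof}

\subsection{Proofs of Theorems \ref{thm:example} and \ref{thm:trichotomy} and Corollary \ref{cor:undecidable}}

\subsubsection*{Proof of Theorem \ref{thm:example}}
Take the arithmetic machine with $N=1$, whose only residue is working and has multiplier $1$. It runs forever and has no accepting residue. By Propositions \ref{prop:three} and \ref{prop:growth}, the reversible automaton $\partial\MM$ has the required properties.\qed

\subsubsection*{Proof of Theorem \ref{thm:trichotomy}}
Convert the two-counter machine into an arithmetic machine as in Section \ref{sec:machines}, and let $\MN=\partial\MM$. Since $P_{\MN}$ is anti-isomorphic to $D_{\MM}$, the theorem follows from Proposition \ref{prop:three}.\qed

\subsubsection*{Proof of Corollary \ref{cor:undecidable}}
It is undecidable whether a two-counter machine started with empty counters halts \cite{Min}. Declare first that all halting states are rejecting. By Proposition \ref{prop:three}, the group $P_{\MM}$ is finite if and only if the machine halts, and the same holds for the semigroup $P_{\partial\MM}$. Declare next that all halting states are accepting. Then $P_{\partial\MM}$ contains a free subsemigroup of rank two if the machine halts, and it is periodic otherwise.\qed

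\section{Outlook}\label{sec:outlook}

The reversible automata constructed here are not invertible. The proof depends on this, since the sorting gates erase whatever is not correctly encoded. We therefore do not settle the conjecture of Godin and Klimann that an infinite group generated by a bireversible automaton has an element of infinite order. Caprace and Vast \cite{CV} discuss this conjecture and give a recent sufficient condition for its conclusion. Theorem \ref{thm:example} shows that a proof of the conjecture cannot rest on reversibility alone.

\subsection{Algorithmic questions}
Corollary \ref{cor:undecidable} leaves open the finiteness problem for bireversible automata. Francoeur and Mitrofanov also ask whether one can decide, given an invertible automaton $\MM$ and a word $u$, if the orbit $P_{\MM}\cdot u^\omega$ is finite. We have shown that one cannot decide whether this orbit is finite for every $u$, but our argument does not apply to a single prescribed word.

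\end{document}
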